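\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\An}{\mathbb{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\ld}{\lambda}
\newcommand{\wick}[1]{{:}#1{:}}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Sine-Liouville gravity]{Sine-Liouville gravity and its phase transition}
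\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the sine-Gordon model with momentum $0<p<1$ coupled to critical Liouville gravity on a closed surface. After defining the interaction by multiplicative chaos, we show that there is a constant $\kappa\in(0,\infty)$ such that the path integral with cosmological constant $\mu$ and coupling $\ld$ converges if $\mu>\kappa|\ld|^{2/(2-p)}$ and diverges if $\mu<\kappa|\ld|^{2/(2-p)}$. This constructs the model and establishes the existence of the transition that Moore predicted in 1992 from the $c=1$ matrix model. The constant $\kappa$ depends only on $p$, and not on the genus, the metric or the insertions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{A non-conformal field on a fluctuating surface}

Fix a closed, connected, oriented surface $\Sigma$ with a smooth metric $g$, of scalar curvature $R$ and area element $dv$. The sine-Gordon model coupled to gravity, or sine-Liouville gravity, is the formal measure $e^{-S}D\Phi\,DY$ with action
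\begin{equation}\label{action}
S=\frac1{4\pi}\int_\Sigma\big(|\nabla\Phi|^2+|\nabla Y|^2+2R\Phi\big)dv+\mu\int_\Sigma e^{2\Phi}dv-\ld\int_\Sigma e^{\al\Phi}\cos(pY)\,dv,
\end{equation}
where throughout the paper
\[
0<p<1,\qquad \al=2-p.
\]
Here $\Phi$ is the Liouville field, $Y$ is the matter field and $\mu$ is the cosmological constant. The value of $\al$ makes the last term marginal.

The model was introduced by Moore \cite{Moo} as a two-dimensional string in a non-trivial background. It was studied further in \cite{HK} and underlies the matrix model for the two-dimensional black hole \cite{KKK}; see \cite{Kos} for a recent account. Moore defines the theory by its power series in $\ld$ and takes the coefficients from the $c=1$ matrix model. On the sphere and for $0<p<1$, he finds that the series becomes singular at a finite positive value of $\ld^2\mu^{p-2}$, and that its continuation past this value is not real. He interprets this as a gravitational phase transition (the line between regions I and IV in \cite[Section 4]{Moo}). These arguments rely on the duality with the matrix model, and leave open whether the integral of $e^{-S}$ converges for any $\ld\neq0$.

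The separate pieces of \eqref{action} are well understood. For a frozen smooth $\Phi$ one gets the usual sine-Gordon model; see \cite{Fro,JSW} for small $p$, and \cite{BRV,Mey} for recent work on larger $p$. For $\ld=0$ one gets Liouville theory, built by David, Kupiainen, Rhodes and Vargas \cite{DKRV} and, in higher genus and including the critical exponent used here, by Guillarmou, Rhodes and Vargas \cite{GRV}. The work closest to ours is that of Lacoin, Rhodes and Vargas \cite{LRV1}, who constructed the tachyon field $e^{\al\Phi+ipY}$ as a random distribution for $0<p<1$. The same authors constructed Liouville theory perturbed by the Mabuchi energy \cite{LRV2}, and Huang \cite{Hua} obtained tail bounds for ratios of real chaos measures. To our knowledge, no exponential moment of the tachyon under the Liouville measure has been shown to be finite. We prove that such moments are finite up to a universal threshold, and infinite beyond it.

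\subsection{Main results and outline of the argument}

We first interpret the quadratic and linear terms of \eqref{action}, as in \cite{DKRV,GRV}. Insert factors $e^{a_j\Phi(z_j)}$ at finitely many distinct points $z_j$, subject to the Seiberg bounds
\begin{equation}\label{Seiberg}
a_j<2,\qquad s:=\sum_ja_j-2\chi(\Sigma)>0.
\end{equation}
No insertion is needed in genus at least two. Let $G$ be the mean zero kernel of $2\pi(-\Delta_g)^{-1}$, and let $X$ be the Gaussian free field (GFF) with covariance $G$. Set
\[
\Phi=c+X+H,\qquad H=\sum_ja_jG(\cdot,z_j)-\frac1{2\pi}\int_\Sigma G(\cdot,y)R(y)\,dv(y),
\]
where $(c,X)$ is distributed according to the $\sigma$-finite measure $\nu=e^{sc}dc\otimes\Prob$. The field $Y$ is an independent GFF plus an independent constant $\theta$, uniform in $[0,2\pi/p)$. We write $\nu[\,\cdot\,]$ for integrals against $\nu$, and $\E_Y$ for the expectation in $Y$.

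The last two integrals in \eqref{action} need renormalization. They become the total mass $M(\Sigma)$ of the critical chaos of $\Phi$ and the integrated tachyon $T(\Sigma)$, both defined in Section \ref{SEC:objects}. The partition function is then
\begin{equation}\label{Z}
\ZZ(\mu,\ld)=\nu\Big[\E_Y\,e^{-\mu M(\Sigma)+\ld T(\Sigma)}\Big]\in(0,\infty].
\end{equation}
It is even in $\ld$, since shifting $\theta$ by $\pi/p$ changes the sign of $T$. Our first result says when it is finite.

\begin{theorem}\label{THM:main}
For every $p\in(0,1)$ there is a constant $\kappa=\kappa(p)\in(0,\infty)$ such that, for every $(\Sigma,g)$, all insertions satisfying \eqref{Seiberg} and all $\mu,\ld\in\R$,
\[
\ZZ(\mu,\ld)<\infty\ \text{ if }\ \mu>\kappa|\ld|^{2/\al},\qquad
\ZZ(\mu,\ld)=\infty\ \text{ if }\ \mu<\kappa|\ld|^{2/\al}.
\]
\end{theorem}

The difficulty is that $T$ is not controlled by $M$ in any pointwise sense, and that both are heavy tailed when $c$ is fixed. The proof has three parts.

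To get $\kappa<\infty$, we follow the fields through a continuous scale decomposition. We exhibit a function $V(z,y)$ which behaves like $\mu|z|e^{2z}-\ld e^{\al z}\cos(py)$ as $z\to-\infty$ and satisfies a differential inequality. This inequality makes the exponential of minus the corresponding local action a supermartingale.

To get $\kappa>0$, we force the surface to split into $n$ cells of area of order one, on each of which $Y$ is close to $0$. This costs $e^{-Cn}$ in probability and gains a factor exponential in $\ld n$.

Finally, we show that the threshold is a local quantity. We cut $\Sigma$ into discs, which interact only through smooth modes of the fields. These modes can be decoupled with an arbitrarily small loss in $(\mu,\ld)$ provided their tails are lighter than any Gaussian. The area term gives this for the upper tails. It does not for the lower tails, and we remove those by a correlation inequality.

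Our second result describes the model below the transition. Let $M_0$ and $T_0$ be the values of $M(\Sigma)$ and $T(\Sigma)$ at $c=0$. The change of variables $A=e^{2c}M_0$ gives
\begin{equation}\label{ZA}
\ZZ(\mu,\ld)=\int_0^\infty e^{-\mu A}\ZZ_A(\ld)\,dA,\qquad
\ZZ_A(\ld)=\tfrac12A^{\frac s2-1}\,\E\Big[M_0^{-\frac s2}\cosh\big(\ld(A/M_0)^{\frac\al2}T_0\big)\Big],
\end{equation}
and $\ZZ_A$ is the partition function at fixed area $A$.

\begin{theorem}\label{THM:model}
In the setting of Theorem \ref{THM:main}, the following hold.

\textup{(i)} If $\mu>\kappa|\ld|^{2/\al}$, the integrand of \eqref{Z} defines a probability law for $(\Phi,Y)$. It is Weyl covariant: if $(\Phi',Y')$ has the law associated with $e^{2\omega}g$, then $(\Phi'+2\omega,Y')$ has the law associated with $g$, the matter field being taken modulo $2\pi/p$.

\textup{(ii)} For $\mu>0$, the perturbation series
\[
\sum_{n\ge0}\frac{\ld^{2n}}{(2n)!}\,\nu\big[e^{-\mu M(\Sigma)}\,\E_YT(\Sigma)^{2n}\big]
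\]
has radius of convergence exactly $(\mu/\kappa)^{\al/2}$, and its sum for real $\ld$ is $\ZZ(\mu,\ld)$.

\textup{(iii)} For every $\ld\in\R$, the quantity $\ZZ_A(\ld)$ is finite for all $A>0$, and
\[
\limsup_{A\to\infty}A^{-1}\log\ZZ_A(\ld)=\kappa|\ld|^{2/\al}.
\]
\end{theorem}

We add two comments on the scope and the method.

\begin{remark}
The range $0<p<1$ is the one in which the tachyon is constructed in \cite{LRV1}. It is also the whole range of relevant perturbations for which Moore finds a singularity at real coupling. For $1<p<2$ the Wick normalized tachyon diverges (phase III of \cite{LRV1}), and we do not treat $p\geq1$. We do not compute $\kappa$, for which \cite{Moo} predicts an explicit value, nor the behaviour on the critical curve. The conformal structure of $\Sigma$ is fixed throughout.
\end{remark}

\begin{remark}
The inequality for $V$ is the supersolution form of the local potential approximation to the renormalization group \cite{Fel}. Hamilton--Jacobi majorants were used by Brydges and Kennedy \cite{BK}, and martingales in the scale parameter were used for the sine-Gordon model in \cite{LRV3}. Our supermartingale is also akin to the multiplicative martingales of branching Brownian motion \cite{Nev}. Light upper tails for smooth modes under a constraint on the area appear, for subcritical chaos, in \cite{LRV2}.
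\end{remark}

\subsection*{Plan of the paper}
Section \ref{SEC:objects} defines $M$ and $T$. In Section \ref{SEC:local} we work in the unit disc, define $\kappa$ and prove that $0<\kappa<\infty$. Section \ref{SEC:global} transfers these results to $\Sigma$ and proves both theorems. The correlation inequality used there is proved in Section \ref{SEC:FKG}. Appendix \ref{SEC:app} contains three Gaussian estimates.

\section{Construction of the interaction terms}\label{SEC:objects}

\subsection{Chaos measures}

Let $X$ be a centered Gaussian field, on $\Sigma$ or on a planar domain, with covariance $-\log d(x,y)+\Gamma(x,y)$ where $\Gamma$ is continuous. We only use free fields and their high frequency parts. For $a\in(0,2)$ or $a=ip$ we write
\[
[e^{aX}]=e^{a^2\Gamma(x,x)/2}\,\wick{e^{aX}}.
\]
This is the normalization $\lim\eps^{a^2/2}e^{aX_\eps}$ by circle averages. It is consistent with the rule $[e^{a(X+h)}]=e^{ah}[e^{aX}]$ for continuous $h$. Define
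\begin{equation}\label{defM}
M_a[X+h]=e^{ah}[e^{aX}]\,dv,\qquad M[X+h]=\lim_{a\uparrow2}\frac{M_a[X+h]}{4-2a}.
\end{equation}
We use the following facts from \cite{APS,BP,DRSV,Pow}. The limit in \eqref{defM} exists in probability for the vague topology, and it is the critical (derivative) chaos. The measures $M_a$ and $M$ are local functions of the field. Almost surely they have full support, have no atoms, and do not charge a given Lebesgue null set. The $M$-mass of a non-empty open set has all negative moments.

On $\Sigma$ we define $M_a=M_a[\Phi]$ and $M=M[\Phi]$ on $\Sigma^\circ=\Sigma\setminus\{z_j\}$, where $H$ is continuous, and give no mass to the points $z_j$.

\subsection{The Coulomb gas}

Let $Y$ be the matter field on $\Sigma$, or a Dirichlet GFF in the unit disc $D$. Let $m$ be a finite complex measure with compact support. We say that $m$ has \emph{finite energy} if
\[
\iint d(x,y)^{-p^2}\,|m|(dx)\,|m|(dy)<\infty.
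\]
In this case the Wiener chaos expansion of $I(m)=\int[e^{ipY}]\,dm$ converges in $L^2$ and defines it. Adding a continuous function $h'$ to $Y$ replaces $m$ by $e^{iph'}m$. We set
\[
T(B)=T[\Phi,Y](B)=\re I\big(\one_BM_\al[\Phi]\big),\qquad \Xi(m)=\E_Y\,e^{\re I(m)}.
\]
Conditioning on $\Phi$ in this way is the approach of \cite{LRV1}. The finiteness of the energies that we need will come out of Proposition \ref{PROP:stab} and Lemma \ref{LEM:finite}.

Let $Y_t$ be a martingale approximation of $Y$ by smooth fields with independent increments, and let $K_t$ be the covariance of its Gaussian part. On $\Sigma$ we take $\theta$ plus a truncated eigenfunction expansion, and on $D$ we use the next subsection. For any finite $m$, put $I_t(m)=\int\E\big([e^{ipY}]\,|\,Y_t\big)dm$. Expanding the exponential gives
\begin{equation}\label{Coulomb}
\Xi_t(m):=\E_Y\,e^{\re I_t(m)}=\sum_{n\ge0}\frac1{2^nn!}\sum_{\epsilon\in\{\pm\}^n}\int e^{-p^2\sum_{i<j}\epsilon_i\epsilon_jK_t(x_i,x_j)}\prod_ie^{-\frac{p^2}2\Gamma(x_i,x_i)}m^{\epsilon_i}(dx_i),
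\end{equation}
with $m^+=m$ and $m^-=\overline m$. On $\Sigma$, only the terms with $\sum\epsilon_i=0$ are kept. In particular, $\Xi_t$ is continuous for the weak convergence of positive measures on a compact set.

\begin{lemma}\label{LEM:gas}
\textup{(i)} The quantity $\Xi_t(m)$ is non-decreasing in $t$. If $m$ has finite energy, its limit is $\Xi(m)$. If $m\ge0$ and $\sup_t\Xi_t(m)<\infty$ in the disc, then $m$ has finite energy.

\textup{(ii)} If $|m|\le m'$, then $\Xi_t(m)\le\Xi_t(m')$. The same holds for $\Xi$ if $m'$ has finite energy.
\end{lemma}

\begin{proof}
The first two claims follow from Jensen's inequality and Fatou's lemma, since $I_t(m)$ is a martingale. For the third, keep the term $n=2$, $\epsilon=(+,-)$ in \eqref{Coulomb} and use Fatou's lemma, as $K_t$ converges pointwise to the covariance of $Y$. Part (ii) holds because the kernels in \eqref{Coulomb} are positive.
\end{proof}

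Let $\psi:D\to\Sigma$ be a conformal embedding, write $\psi^*g=e^{2\sigma}|dx|^2$, and set $\Phi^\psi=\Phi\circ\psi+2\sigma$. Passing to the flat metric replaces $\Gamma(x,x)$ by $\Gamma(x,x)-\sigma(x)$. Thus
\[
\psi^*M_a[\Phi]=e^{(2-a)^2\sigma/2}M_a[\Phi^\psi],\qquad [e^{ipY}]\circ\psi=e^{-p^2\sigma/2}[e^{ipY\circ\psi}].
\]
As $2-\al=p$, we obtain for $B\Subset D$
\begin{equation}\label{chart}
M[\Phi](\psi B)=M[\Phi^\psi](B),\qquad T[\Phi,Y](\psi B)=T[\Phi^\psi,Y\circ\psi](B).
\end{equation}

\subsection{Scale decomposition in the disc}\label{SUB:scale}

In this subsection and in Section \ref{SEC:local}, $X$ and $Y$ are independent Dirichlet GFFs in $D$, with covariance $G_D=2\pi(-\Delta_D)^{-1}$. We write
\[
D_r=\{|x|<r\},\qquad G_w=G_D(\cdot,w),\qquad \|X\|=\|X\|_{H^{-1}(D)},\qquad \|f\|_\nabla^2=\frac1{2\pi}\int|\nabla f|^2.
\]
Fix a kernel $k$ on $\R^2$ with $k(0)=1$, which is the convolution square of a smooth, radial, non-negative function with compact support. After a dilation of $k$, we may assume that
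\begin{equation}\label{knorm}
\int_0^\infty k(e^ux)\,du=-\log|x|+o(1)\quad\text{as }x\to0.
\end{equation}
Let $\varrho$ be the radius of its support. The radial profile $\hat k\ge0$ of its Fourier transform is an even Schwartz function, whose one-dimensional Fourier transform is supported in $[-\varrho,\varrho]$. Moreover $\int_0^\infty\tau\hat k(\tau)d\tau=2\pi$, so that
\[
G_D=\int_\R e^{-2u}\,\hat k\big(e^{-u}\sqrt{-\Delta_D}\big)\,du.
\]
Truncating this integral to $u\le t$ defines smooth fields $X_t$ and $Y_t$, with independent increments in $t$. This is the finite range decomposition of \cite{Bau}. Define $t(r)$ by $\varrho e^{-t(r)}=(1-r)/2$. By finite speed of propagation for the wave equation,
\begin{equation}\label{bracket}
d\langle X_t(x),X_t(y)\rangle=k\big(e^t(x-y)\big)dt\qquad\text{for }t\ge t(r),\quad x,y\in D_{(1+r)/2},
\end{equation}
and likewise for $Y$. In this range, \eqref{knorm} gives $\E([e^{aX}]\,|\,X_t)=e^{aX_t-a^2t/2}$.

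By \eqref{bracket}, near $\overline{D_r}$ the field $X$ is the sum of a smooth field and an independent $\star$-scale invariant field. Let $h\in C(D)$ and $\zeta_t=X_t+h-2t$. The results of \cite{DRSV} (see also \cite[Section 2]{Pow}) give, almost surely as $t\to\infty$,
\begin{equation}\label{DRSV}
\sup_{D_r}\zeta_t\to-\infty,\qquad e^{2t}\int_{D_r}e^{2\zeta_t}\to0,\qquad e^{2t}\int_{D_r}|\zeta_t|e^{2\zeta_t}\to M[X+h](D_r).
\end{equation}

\section{Local theory}\label{SEC:local}

\subsection{A stability estimate}

Let $K=\|k\|_{L^1}$ and
\[
\LL=\tfrac12(\partial_z^2+\partial_y^2)-2\partial_z+2=\tfrac12(\partial_z-2)^2+\tfrac12\partial_y^2.
\]
This operator annihilates $ze^{2z}$ and $e^{\al z}\cos(py)$, which correspond to $M$ and $T$.

\begin{lemma}\label{LEM:V}
There are $\mu_0,\ld_0,c_0,C_0>0$ and $V\in C^2(\R^2)$, with $|\nabla V|\lesssim1+|z|$, such that
\[
\LL V\ge\tfrac K2|\nabla V|^2,\qquad V\ge c_0z_+^2-C_0,
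\]
and such that, for some bounded function $\beta$,
\[
V(z,y)=\big(\mu_0|z|+\beta(z)\big)e^{2z}-\ld_0e^{\al z}\cos(py)\qquad\text{for }z\le-1.
\]
\end{lemma}

\begin{proof}
Let $\varphi(z)=e^{2\al z}$ for $z\le0$ and $\varphi(z)=1+z^2$ for $z\ge0$. The function
\[
V_0(z)=2e^{2z}\int_z^\infty(x-z)e^{-2x}\varphi(x)\,dx
\]
is positive and solves $\LL V_0=\varphi$. For $z\ge0$ it is a quadratic polynomial, and it is at least $z^2/2$. Since $\al>1$, the function $(1+|x|)e^{-2x}\varphi(x)$ is integrable on $\R$. Hence, for $z\le0$,
\[
V_0(z)=\big(\mu_*|z|+O(1)\big)e^{2z},\qquad |V_0'(z)|\lesssim(1+|z|)e^{2z},\qquad \mu_*=2\int_\R e^{-2x}\varphi(x)dx.
\]
Since $\al<2$, it follows that $|V_0'|^2\lesssim\varphi$ on $\R$.

Let $\chi$ be a smooth function equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$, and put $V_1=\chi(z)e^{\al z}\cos(py)$. Then $|\nabla V_1|^2\lesssim\varphi$, and $\LL V_1$ is bounded and supported in $-1\le z\le0$. For small $\delta>0$ we therefore have
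\[
\LL(V_0-\delta V_1)\ge\tfrac12\varphi\gtrsim|\nabla(V_0-\delta V_1)|^2.
\]
The left side is linear and the right side is quadratic. So $V=\eps(V_0-\delta V_1)$ has all the required properties when $\eps>0$ is small.
\end{proof}

\begin{proposition}\label{PROP:stab}
Let $r<1$, $t\ge t(r)$ and $h\in C(D)$. Almost surely $\one_{D_r}M_\al[X+h]$ has finite energy, and
\begin{equation}\label{stab}
\E\Big[e^{-\mu_0M[X+h](D_r)+\ld_0T[X+h,Y](D_r)}\,\Big|\,X_t\Big]\le\exp\Big(\pi C_0e^{2t}-c_0e^{2t}\int_{D_r}(X_t+h-2t)_+^2\Big).
\end{equation}
The same bound holds with $T[X+h,Y](D_r)$ replaced by $M_\al[X+h](D_r)$, or by $0$.
\end{proposition}

\begin{proof}
For $u\ge t$, set
\[
\UU_u=e^{2u}\int_{D_r}V\big(\zeta_u(x),Y_u(x)\big)\,dx.
\]
By \eqref{bracket}, It\^o's formula and the stochastic Fubini theorem,
\[
d\UU_u=e^{2u}\int_{D_r}\LL V\,dx\,du+dN_u,
\]
where $N$ is a continuous martingale. Write $\nabla V_x$ for $\nabla V(\zeta_u(x),Y_u(x))$. Young's inequality gives
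\[
\frac{d\langle N\rangle_u}{du}=e^{4u}\iint_{D_r^2}\nabla V_x\cdot\nabla V_{x'}\,k\big(e^u(x-x')\big)\,dx\,dx'\le Ke^{2u}\int_{D_r}|\nabla V_x|^2dx.
\]
By Lemma \ref{LEM:V}, the drift of $e^{-\UU_u}$ is non-positive. Being positive, this process is a supermartingale. Its initial value $e^{-\UU_t}$ is at most the right side of \eqref{stab}, so the same is true of $\E[e^{-\UU_u}|X_t]$.

Let $m_u=\ld_0\one_{D_r}e^{\al(X_u+h)-\al^2u/2}dx$. Almost surely $m_u$ converges weakly to $m=\ld_0\one_{D_r}M_\al[X+h]$. Since $(p^2-\al^2)/2=2-2\al$, we have
\[
\re I_u(m_u)=\ld_0e^{2u}\int_{D_r}e^{\al\zeta_u}\cos(pY_u)\,dx.
\]
By \eqref{DRSV}, for almost every realization of $(X_u)_u$ and all large $u$, we can thus write $\UU_u=A_u-\re I_u(m_u)$. Here $A_u$ does not depend on $Y$ and tends to $\mu_0M[X+h](D_r)$. For fixed $v$ and large $u$, Lemma \ref{LEM:gas} then gives
\[
\E_Y\,e^{-\UU_u}=e^{-A_u}\,\Xi_u(m_u)\ge e^{-A_u}\,\Xi_v(m_u).
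\]
Let $u\to\infty$ with Fatou's lemma, and then let $v\to\infty$. We find that
\[
\E\big[e^{-\mu_0M[X+h](D_r)}\sup\nolimits_v\Xi_v(m)\,\big|\,X_t\big]
\]
is at most the right side of \eqref{stab}. By Lemma \ref{LEM:gas}(i), $m$ has finite energy and \eqref{stab} holds.

For the last claim, note that $\Gamma(x,x)=\log(1-|x|^2)\le0$ in the disc. Hence $\E_YT(D_r)\ge M_\al(D_r)\ge0$, and Jensen's inequality concludes.
\end{proof}

\subsection{The critical constant}

For $0<r<r'<1$, $L\ge0$ and a function $h$, define
\[
W_{r,r',L}(\mu,\ld;h)=\E\exp\Big(-\mu M[X+h](D_{r'})+\ld T[X+h,Y](D_r)-L\|X\|^2\Big).
\]
This is non-increasing in $r'$, $L$ and $\mu$ when $\mu\geq0$. By Lemma \ref{LEM:gas}(ii), it is non-decreasing in $r$ and $\ld$ when $\ld\geq0$. The term $L\|X\|^2$ makes the next definition insensitive to the smooth modes of $X$.

\begin{definition}
A pair $(\mu,\ld)\in(0,\infty)^2$ is \emph{locally stable} if for every $r<1$ there are $r'\in(r,1)$ and $L$ such that $W_{r,r',L}(\mu,\ld;0)<\infty$. We let $\kappa$ be the infimum of $\mu\ld^{-2/\al}$ over all locally stable pairs.
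\end{definition}

This number depends only on $p$. It is finite, since $(\mu_0,\ld_0)$ is locally stable by Proposition \ref{PROP:stab}.

To handle insertions we use Girsanov's formula for chaos measures \cite{BP}. For $a\in(0,2)$ and measurable $F\ge0$, it reads
\begin{equation}\label{root}
\int_{D_r}\E\big[F(X+aG_w)\big](1-|w|^2)^{a^2/2}dw=\E\big[F(X)\,M_a[X](D_r)\big].
\end{equation}
In particular, for almost every $w$, the measures $M[X+aG_w]$ and $M_\al[X+aG_w]$ are almost surely locally finite in $D$, and the second has locally finite energy.

\begin{proposition}\label{PROP:local}
Let $\ld>0$, $\mu>\kappa\ld^{2/\al}$ and $a\in\{0\}\cup(1,2)$. For almost every $w\in D$ and every $r<1$, there are $r'\in(r,1)$, $L$ and $C$ such that
\begin{equation}\label{local}
W_{r,r',L}(\mu,\ld;aG_w+f)\le Ce^{C\|f\|_\nabla^2}\qquad\text{for all }f\in C_c^\infty(D).
\end{equation}
\end{proposition}

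\begin{proof}
Below, $q>1$ is close to $1$ and $q'$ is its conjugate exponent.

\emph{Step 1: the pair $(\mu,\ld)$ is locally stable.} Choose $q$ and a locally stable pair $(\mu_1,\ld_1)$ with $q\mu(q\ld)^{-2/\al}\ge\mu_1\ld_1^{-2/\al}$. Define $b$ by $q\ld=\ld_1e^{\al b}$, so that $q\mu\ge\mu_1e^{2b}$. Given $r$, take the radius $r'$ associated with $(\mu_1,\ld_1)$, and set
\[
\Psi(X,Y)=\exp\tfrac1q\big(-\mu_1M[X](D_{r'})+\ld_1T[X,Y](D_r)\big).
\]
If $f\in C_c^\infty(D)$ equals $b$ on $D_{r'}$, then $\Psi(X+f,Y)\ge e^{-\mu M[X](D_{r'})+\ld T[X,Y](D_r)}$. Lemma \ref{LEM:shift} now gives the claim.

\emph{Step 2: the case $f=0$.} By Step 1 we may assume $a\in(1,2)$. We apply the last assertion of Proposition \ref{PROP:stab} with momentum $2-a$ in place of $p$, and with $h$ constant. It shows that for every $\eps>0$ there is $\delta>0$ with $\E\,e^{-\eps M(D_r)+\delta M_a(D_r)}<\infty$. So $M_a(D_r)e^{-\eps M(D_r)}$ has moments of all orders.

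Choose $\eps$ and $q$ with $q(\mu-\eps)>\kappa(q\ld)^{2/\al}$. H\"older's inequality gives
\begin{multline*}
\E\Big[M_a(D_r)\,e^{-\mu M(D_{r'})+\ld T(D_r)-L\|X\|^2}\Big]\\
\le\big\|M_a(D_r)e^{-\eps M(D_r)}\big\|_{L^{q'}}\,W_{r,r',qL}\big(q(\mu-\eps),q\ld;0\big)^{1/q}.
\end{multline*}
By Step 1, this is finite for suitable $r'$ and $L$. Now use \eqref{root} and the bound $\|X+aG_w\|^2\le2\|X\|^2+C$. We get $W_{r,r',2L}(\mu,\ld;aG_w)<\infty$ for almost every $w\in D_r$. It suffices to do this along a sequence $r\uparrow1$, so the exceptional set of $w$ can be chosen independent of $r$.

\emph{Step 3: general $f$.} Apply Step 2 to $(q\mu,q\ld)$. Then apply Lemma \ref{LEM:shift} to
\[
\Psi(X,Y)=\exp\big(-\mu M[X+aG_w](D_{r'})+\ld T[X+aG_w,Y](D_r)\big).\qedhere
\]
\end{proof}

\subsection{Instability at strong coupling}

\begin{proposition}\label{PROP:positive}
We have $\kappa>0$.
\end{proposition}

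\begin{proof}
Suppose that $\kappa=0$, and fix $\ld>0$. Apply \eqref{local} with $a=0$, $\mu=1$, $r=\frac12$, and with $f$ a multiple of a fixed cutoff. This gives $r'$, $L$ and $C$ such that
\begin{equation}\label{contra}
W_{\frac12,r',L}(1,\ld;2t)\le Ce^{Ct^2}\qquad\text{for all }t.
\end{equation}
We bound the left side from below for large integers $t$. Put $n=e^{2t}$. The constants $b,c_1,c_2,C_3$ below depend only on $p$ and $k$.

\emph{High frequencies.} By \eqref{bracket}, near $e^tD_{r'}$ the field $(X-X_t)(e^{-t}\cdot)$ is a copy of the stationary field with covariance $\int_0^\infty k(e^u\cdot)du$. That field has range of dependence $\varrho$. Let $M^*$ and $M_\al^*$ be its chaos measures. By \eqref{knorm},
\begin{equation}\label{scaling}
\begin{aligned}
M[X+2t](D_{r'})&=\int_{e^tD_{r'}}e^{2X_t(e^{-t}x)}M^*(dx),\\
\E\big(T[X+2t,Y](D_{\frac12})\,\big|\,X,Y_t\big)&=\int_{e^tD_{1/2}}\big(e^{\al X_t}\cos(pY_t)\big)(e^{-t}x)\,M_\al^*(dx).
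\end{aligned}
\end{equation}
The disc $e^tD_{1/2}$ contains a number proportional to $n$ of unit squares at mutual distance larger than $\varrho$. Their $M_\al^*$-masses are independent, identically distributed and positive. Hence there are $c_1,c_2>0$ with
\[
\Prob\big(M_\al^*(e^tD_{1/2})<c_1n\big)\le e^{-2c_2n}.
\]

Next, $e^tD_{r'}$ meets at most $4n$ squares $S$ of the unit grid. Each event $\{M^*(S)>b\}$ is independent of the family formed by all but $d$ of the others, where $d$ depends only on $\varrho$. Choose $x\in(0,1)$ with $(1-x)^4\ge e^{-c_2}$, and then $b$ with $\Prob(M^*(S)>b)\le x(1-x)^d$. By the Lov\'asz local lemma \cite[Lemma 5.1.1]{AS}, none of these events occurs with probability at least $(1-x)^{4n}\ge e^{-c_2n}$. For large $t$, the event
\[
E_1=\big\{M^*(e^tD_{r'})\le4bn,\ \ M_\al^*(e^tD_{1/2})\ge c_1n\big\}
\]
therefore has probability at least $\frac12e^{-c_2n}$.

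\emph{Low frequencies.} Fix a positive integer $t_0\ge t(r')$. Since $X_{t_0}$ is a smooth centered Gaussian field, with positive probability we have $\sup_{D_{r'}}|X_{t_0}|\le\frac12$ and $\|X_{t_0}\|\le1$. For $t_0\le j<t$, the increment $X_{j+1}-X_j$ has on $D_{r'}$ the law of $\xi(e^j\cdot)$, where $\xi$ is a fixed smooth stationary field. By Lemma \ref{LEM:ball},
\[
\Prob\Big(\sup_{D_{r'}}|X_{j+1}-X_j|\le\tfrac14(t-j)^{-2}\Big)\ge\exp\big(-C'e^{2j}(t-j)^6\big),
\]
with $C'$ depending only on $k$. The increments are independent, and the same bounds hold for $Y$. So the event
\[
E_2=\big\{|X_t|\le1\text{ and }|Y_t|\le1\text{ on }D_{r'},\ \ \|X_{t_0}\|\le1\big\}
\]
has probability at least $\delta e^{-C_3n}$, where $\delta>0$ does not depend on $t$. It is independent of $E_1$.

\emph{Conclusion.} Let $C_4=c_2+C_3+1$. The covariance of $X-X_{t_0}$ in $H^{-1}(D)$ tends to $0$ in trace norm as $t_0\to\infty$. We can thus fix $t_0$ so large that
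\[
\Prob\big(4L\|X-X_{t_0}\|^2>n\big)\le2e^{-C_4n}\qquad\text{for all }n.
\]
For large $t$, the event $E_1\cap E_2\cap\{L\|X\|^2\le n\}$ then has probability at least $e^{-C_4n}$. It does not depend on $Y-Y_t$. Jensen's inequality in $Y-Y_t$ and \eqref{scaling} give
\[
W_{\frac12,r',L}(1,\ld;2t)\ge\exp\Big(n\big(\ld c_1e^{-2}\cos1-4e^2b-1-C_4\big)\Big).
\]
If $\ld$ was chosen large enough, this contradicts \eqref{contra} as $t\to\infty$.
\end{proof}

\section{Global theory}\label{SEC:global}

We return to $\Sigma$, where $\ZZ(\mu,\ld)=\nu[e^{-\mu M(\Sigma)}\,\Xi(\ld M_\al)]$.

\subsection{Cutting the surface}

Let $U_1,\dots,U_J\subset\Sigma$ be disjoint Jordan domains with piecewise smooth boundaries. Assume that each contains at most one insertion, and that there is none on their boundaries. Let $\psi_i:D\to U_i$ be conformal maps. Denote by $a^{(i)}$ the weight of the insertion in $U_i$ and by $w_i$ its preimage, with $a^{(i)}=0$ if there is none.

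\begin{lemma}\label{LEM:Markov}
We have
\[
\Phi^{\psi_i}=X^i+a^{(i)}G_{w_i}+h_i,\qquad Y\circ\psi_i=Y^i+h_i'\pmod{2\pi/p},
\]
where $h_i$ and $h_i'$ are smooth in $D$, and the $X^i,Y^i$ are independent Dirichlet GFFs. Under $\nu\otimes\Prob$, these GFFs are independent of $(h_i,h_i')_i$ and of $\Phi$ outside $\bigcup\overline{U_i}$, in the sense that the joint distribution is a product measure. Moreover $X^i$ and $h_i-c$ are measurable affine functions of $X$.
\end{lemma}

\begin{proof}
By the Markov property of the GFF, $X=\sum_i\widetilde X^i-\ell+\mathfrak h$. Here the $\widetilde X^i$ are Dirichlet GFFs in the $U_i$, the number $\ell$ is the average of their sum over $\Sigma$, and $\mathfrak h$ is independent of them and harmonic in each $U_i$. Put $c'=c-\ell$, so that $e^{sc}dc=e^{s\ell}e^{sc'}dc'$. By Girsanov's theorem, the factor $e^{s\ell}$ amounts to a constant factor and a shift of each $\widetilde X^i$ by a deterministic function, smooth in $U_i$. We include this function in $h_i$, together with $c'$, $\mathfrak h$, $2\sigma$ and the smooth function $H\circ\psi_i-a^{(i)}G_{w_i}$. The same argument applies to $Y$, without any shift.
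\end{proof}

\begin{lemma}\label{LEM:finite}
Almost everywhere, $M(\Sigma)$ is finite and $M_\al$ is a finite measure of finite energy. For $\eps>0$ and $F\ge0$,
\begin{equation}\label{L2}
\nu\big[e^{-\eps M(\Sigma)}F(X)\big]\le C_\eps\,\E[F(X)^2]^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
The first claim is local. Increasing $a_j$ multiplies both measures by a function bounded away from zero, so we may assume $a_j\in(1,2)$. Away from the insertions, the claim follows from Lemma \ref{LEM:Markov} and Proposition \ref{PROP:stab}. Near $z_j$ it follows from the sentence after \eqref{root}, because we can choose the chart so that the preimage of $z_j$ is any given point of $D$.

Integrating over $c$ shows that the left side of \eqref{L2} is a constant times $\E[M_0^{-s/2}F(X)]$. We conclude by Cauchy--Schwarz, since $M_0$ has all negative moments.
\end{proof}

In particular $0<\ZZ(\mu,0)<\infty$ for $\mu>0$. We denote by $\langle\cdot\rangle$ the expectation for the Liouville measure $\ZZ(\mu,0)^{-1}e^{-\mu M(\Sigma)}\nu$. We also note that if $\xi$ is a real affine function of $X$, then
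\begin{equation}\label{law}
c+\xi\ \text{ has distribution }\ \E[e^{-s\xi}]\,e^{su}du\ \text{ under }\nu.
\end{equation}

\subsection{Smooth modes}

Call $\rho$ a \emph{test density} if it is a smooth probability density on $\Sigma$, supported in a disc that contains no insertion.

\begin{lemma}\label{LEM:upper}
For every test density $\rho$ and all $\eps,L>0$, we have $\nu\big[e^{-\eps M(\Sigma)+L(\Phi,\rho)_+^2}\big]<\infty$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{LEM:Markov} to one disc containing the support of $\rho$. Up to an additive constant, $(\Phi,\rho)=(X^1+h_1,\tilde\rho)$, where $\tilde\rho$ is a smooth probability density supported in some $D_r$. We claim that for all $\eps,L>0$,
\begin{equation}\label{unif}
\sup_{h\in C(D)}\E\exp\Big(-\eps M[X^1+h](D_r)+L(X^1+h,\tilde\rho)_+^2\Big)<\infty.
\end{equation}
Define $b$ by $2\eps=\mu_0e^{-2b}$, and let $P_t=\|(X^1_t+h-b-2t)_+\|_{L^2(D_r)}$. Since $\tilde\rho\ge0$,
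\[
(X^1+h,\tilde\rho)_+^2\le3\|\tilde\rho\|_{L^2}^2P_t^2+3(b+2t)^2+3(X^1-X^1_t,\tilde\rho)^2.
\]
Proposition \ref{PROP:stab}, applied to $h-b$, gives
\[
\E\big[e^{-2\eps M[X^1+h](D_r)}\,\big|\,X_t^1\big]\le C_t\exp\big(-c_0e^{2t}P_t^2\big).
\]
Fix $t$ so large that $c_0e^{2t}\ge6L\|\tilde\rho\|_{L^2}^2$ and that $\exp(6L(X^1-X_t^1,\tilde\rho)^2)$ is integrable. Then \eqref{unif} follows from the Cauchy--Schwarz inequality, conditionally on $X_t^1$.

Now $(h,\tilde\rho)_+\le(X^1+h,\tilde\rho)_++|(X^1,\tilde\rho)|$. Using Cauchy--Schwarz and \eqref{unif} with larger $\eps$ and $L$, we see that the expectation in \eqref{unif} is at most $Ce^{-(s+1)(h,\tilde\rho)_+}$. For $h=h_1$ this bound is $\nu$-integrable, by \eqref{law} and because $s>0$.
\end{proof}

Given test densities $\rho_1,\dots,\rho_N$ and $b>0$, we set
\[
\Omega_b=\big\{(\Phi,\rho_i)>-b\ \text{ for }1\le i\le N\big\}.
\]

\begin{proposition}\label{PROP:modes}
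Let $\eps,L>0$, and let $AX$ be a measurable linear function of $X$ with values in a separable Hilbert space. There are test densities $\rho_1,\dots,\rho_N$ such that, for every $b>0$,
\[
\nu\Big[e^{-\eps M(\Sigma)+Lc^2+\|AX\|^2}\,\one_{\Omega_b}\Big]<\infty.
\]
\end{proposition}

\begin{proof}
Take test densities $(\rho_i)_{i\ge1}$ whose span is dense in $L^2(\Sigma)$, and put $\xi_i=(\Phi,\rho_i)$. We have $c^2\le3\xi_1^2+3(X,\rho_1)^2+C$. After enlarging $A$, we may therefore replace $Lc^2$ by $3L\xi_1^2$.

Let $B_iX=(X,\rho_i-\rho_1)$, which differs from $\xi_i-\xi_1$ by a constant. A mean zero function annihilated by all the $B_i$ vanishes. By Lemma \ref{LEM:quad} applied to $2A$, there is $N$ such that
\[
Q=\|AX\|^2-\frac N4\sum_{i\le N}(B_iX)^2\qquad\text{satisfies}\qquad\E\,e^{4Q}<\infty.
\]
On $\Omega_b$ we have
\[
3L\xi_1^2+\|AX\|^2\le Q+C\Big(1+b^2+\sum_{i\le N}(\xi_i)_+^2\Big).
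\]
Apply H\"older's inequality for the finite measure $e^{-\eps M(\Sigma)}\nu$. The function $e^Q$ is in $L^2$ by \eqref{L2}, and each $e^{C(\xi_i)_+^2}$ is in $L^{2N}$ by Lemma \ref{LEM:upper}.
\end{proof}

\subsection{Convergence of the path integral}

\begin{proposition}\label{PROP:conv}
If $\ld>0$ and $\mu>\kappa\ld^{2/\al}$, then $\ZZ(\mu,\ld)<\infty$.
\end{proposition}

\begin{proof}
By Corollary \ref{COR:FKG}(ii), we may assume that all $a_j\in(1,2)$. Choose an integer $n\ge3$, an exponent $q>1$ and $\eps>0$ such that
\[
\mu_1:=q(\mu-\eps)>\kappa\ld_1^{2/\al},\qquad\text{where }\ \ld_1=q\tilde\ld,\quad\tilde\ld=\frac n{n-2}\,\ld.
\]

\emph{Step 1: removing the interaction near the cuts.} Take $n$ fine triangulations of $\Sigma$ in general position. More precisely, we require that no point lie on three of the edge sets, that no insertion lie on an edge, and that each triangle contain at most one insertion. Let $\Sigma_l$ be the complement of the open $\delta$-neighbourhood of the $l$-th edge set. By compactness, for small $\delta$ every point belongs to at least $n-2$ of the sets $\Sigma_l$.

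The functions $f_l=n\one_{\Sigma_l}/\sum_{l'}\one_{\Sigma_{l'}}$ have average $1$ over $l$, and $\ld f_l\le\tilde\ld\one_{\Sigma_l}$. By convexity of $\Xi$ and Lemma \ref{LEM:gas}(ii),
\[
\Xi(\ld M_\al)\le\frac1n\sum_{l=1}^n\Xi^l,\qquad\Xi^l:=\Xi\big(\tilde\ld\one_{\Sigma_l}M_\al\big).
\]

\emph{Step 2: decoupling the triangles.} Fix $l$ and apply Lemma \ref{LEM:Markov} to the open triangles $U_1,\dots,U_J$ of the $l$-th triangulation. Choose each $\psi_i$ so that Proposition \ref{PROP:local} applies to $(\mu_1,\ld_1)$, $a^{(i)}$ and $w_i$. Take $r<1$ with $\Sigma_l\subset\bigcup\psi_i(D_r)$, and take $r',L,C$ for which \eqref{local} holds for all $i$. Let $\chi\in C_c^\infty(D)$ be equal to $1$ on $D_{r'}$.

We use Jensen's inequality and \eqref{chart}, and condition on the $h_i'$. Lemma \ref{LEM:gas}(ii) removes the phases $e^{iph_i'}$, and we obtain
\[
(\Xi^l)^q\le\Xi\big(\ld_1\one_{\bigcup\psi_i(D_r)}M_\al\big)\le\prod_{i=1}^J\E_{Y^i}\exp\big(\ld_1T[\Phi^{\psi_i},Y^i](D_r)\big).
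\]
Also $M(\Sigma)\ge\sum_iM[\Phi^{\psi_i}](D_{r'})$. Set
\[
\Lambda_l=\sum_{i=1}^J\Big(L\|X^i\|^2+(C+1)\|\chi h_i\|_\nabla^2\Big).
\]
Integrating over the independent fields $X^i$ with \eqref{local} gives
\[
\nu\big[e^{-\mu_1M(\Sigma)}(\Xi^l)^qe^{-\Lambda_l}\big]\le C^J\nu\big[e^{-\|\chi h_1\|_\nabla^2}\big].
\]
The right side is finite by \eqref{law}, because $\|\chi h_1\|_\nabla$ controls the average of $h_1$ over $D_r$.

\emph{Step 3: removing the penalty.} Let $\Lambda=\sum_l\Lambda_l$. By Lemma \ref{LEM:Markov}, we have $\frac{q'}q\Lambda\le L'(1+c^2)+\|AX\|^2$ for some $L'$ and some $A$ as in Proposition \ref{PROP:modes}. Take the test densities given by that proposition. For all $b$ and $l$, H\"older's inequality gives
\[
\nu\big[e^{-\mu M(\Sigma)}\Xi^l\one_{\Omega_b}\big]\le\nu\big[e^{-\mu_1M(\Sigma)}(\Xi^l)^qe^{-\Lambda}\big]^{\frac1q}\;\nu\big[e^{-q'\eps M(\Sigma)+\frac{q'}q\Lambda}\one_{\Omega_b}\big]^{\frac1{q'}}<\infty.
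\]
Hence $\langle\Xi(\ld M_\al)\one_{\Omega_b}\rangle<\infty$. Choose $b$ so large that $\langle\one_{\Omega_b}\rangle\ge\frac12$. Corollary \ref{COR:FKG}(i) then yields
\[
\langle\Xi(\ld M_\al)\rangle\le2\,\langle\Xi(\ld M_\al)\one_{\Omega_b}\rangle<\infty.\qedhere
\]
\end{proof}

\subsection{Divergence and proof of the main results}

\begin{proposition}\label{PROP:div}
If $\mu,\ld>0$ and $\ZZ(\mu,\ld)<\infty$, then $\mu\ge\kappa\ld^{2/\al}$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{LEM:Markov} to one disc $U=\psi(D)$ without insertion, and fix $r<r'<1$. In this proof we write $X,Y$ for the Dirichlet fields $X^1,Y^1$. By Lemma \ref{LEM:gas}(ii), restricting $T$ to $\psi(D_r)$ does not increase $\ZZ$. The mass $M(\Sigma\setminus U)=M(\Sigma\setminus\overline U)$ is finite and independent of $(X,Y)$. By Fubini's theorem, there are therefore deterministic $h,h'\in C^\infty(D)$ such that $M[X+h](D)<\infty$ almost surely and
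\begin{equation}\label{fullmass}
\E\exp\big(-\mu M[X+h](D)+\ld T[X+h,Y+h'](D_r)\big)<\infty.
\end{equation}

We first discard the mass of $B=D\setminus D_{r'}$. Let $\An=\{r<|x|<1\}$ and write $X=X^\An+\eta$. Here $X^\An$ is a Dirichlet GFF in $\An$, and $\eta$ is independent of it, equal to $X$ in $D_r$, harmonic in $\An$ and zero on $\partial D$. Condition on $\eta$, which determines both chaos measures in $D_r$. The masses of $D_{r'}$ and $B$ are then limits of non-decreasing functions of finitely many circle averages of $X^\An$. These averages are positively correlated Gaussian variables, so they are associated by Pitt's theorem \cite{Pit}. Thus
\[
\E\big[e^{-\mu M[X+h](D)}\,\big|\,\eta\big]\ge\E\big[e^{-\mu M[X+h](D_{r'})}\,\big|\,\eta\big]\;\E\big[e^{-\mu M[X+h](B)}\,\big|\,\eta\big].
\]
Let $\chi$ be smooth, equal to $1$ on $B$ and to $0$ near $\overline{D_r}$. Then $\chi\eta\in H_0^1(\An)$. The Cameron--Martin formula and Cauchy--Schwarz give
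\[
\E\big[e^{-\mu M[X+h](B)}\,\big|\,\eta\big]\ge e^{-\|\chi\eta\|_\nabla^2}\;\E\big[e^{-\frac\mu2M[X^\An+h](B)}\big]^2.
\]
The last expectation is positive, because $\eta$ is bounded on $B$ and $M[X+h](B)$ is finite. Since $T(D_r)$ is a function of $(\eta,Y)$, we deduce from \eqref{fullmass} that
\[
\E\,e^{F-\|\chi\eta\|_\nabla^2}<\infty,\qquad F:=-\mu M[X+h](D_{r'})+\ld T[X+h,Y+h'](D_r).
\]

Let $q>1$. We apply Lemma \ref{LEM:quad} to the linear function $\chi\eta$ of $X$, with $B_1$ the embedding into $H^{-1}(D)$ and $B_i=0$ for $i>1$. For large $L$ it gives
\[
\E\,e^{F/q-L\|X\|^2}\le\big(\E\,e^{F-\|\chi\eta\|_\nabla^2}\big)^{\frac1q}\big(\E\,e^{\frac{q'}q\|\chi\eta\|_\nabla^2-q'L\|X\|^2}\big)^{\frac1{q'}}<\infty.
\]
Finally, apply Lemma \ref{LEM:shift} to $\Psi=e^{F/q^2}$, with shifts equal to $-h$ and $-h'$ on $D_{r'}$. It shows that $W_{r,r',2L}(\mu/q^2,\ld/q^2;0)<\infty$. As $r$ is arbitrary, the pair $(\mu/q^2,\ld/q^2)$ is locally stable. Letting $q\downarrow1$ proves the claim.
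\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:main}]
We have $0<\kappa<\infty$ by Propositions \ref{PROP:stab} and \ref{PROP:positive}. For $\mu>0$, the result follows from Propositions \ref{PROP:conv} and \ref{PROP:div} if $\ld\ne0$, and from Lemma \ref{LEM:finite} if $\ld=0$. For $\mu\le0$, the symmetry of $T$ gives $\ZZ(\mu,\ld)\ge\nu[1]=\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:model}]
(i) The map $\Phi'\mapsto\Phi'+2\omega$ sends the measure $\nu$ for $e^{2\omega}g$ to a constant multiple of the measure $\nu$ for $g$. This is the Gaussian computation behind the Weyl anomaly in \cite{DKRV,GRV}. The law of $Y$ modulo $2\pi/p$ depends only on the conformal class. The above map preserves the fields $\Phi^\psi$, so it preserves $M$ and $T$ by \eqref{chart}. The constant disappears after normalization.

(ii) By symmetry, we can replace $e^{\ld T}$ by $\cosh(\ld T)$ in \eqref{Z}. Tonelli's theorem then identifies $\ZZ(\mu,\ld)$ with the series. Its coefficients are non-negative, so Theorem \ref{THM:main} gives the radius.

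(iii) The function $A^{1-s/2}\ZZ_A(\ld)$ is non-decreasing in $A$, and the integral \eqref{ZA} converges for large $\mu$. So $\ZZ_A(\ld)$ is finite for every $A$. By the same monotonicity, $\limsup A^{-1}\log\ZZ_A(\ld)$ is the abscissa of convergence of \eqref{ZA}, which is $\kappa|\ld|^{2/\al}$.
\end{proof}

\section{A correlation inequality for the Liouville measure}\label{SEC:FKG}

It remains to prove that the Liouville measure satisfies an FKG inequality. We adapt the lattice approximation of Guerra, Rosen and Simon \cite{GRS}, using finite elements. The only earlier results needed are Lemmas \ref{LEM:gas} and \ref{LEM:finite}.

\begin{proposition}\label{PROP:FKG}
Let $\Theta=\min\big(\Xi_t(fM_\al),n\big)$, where $f\in C_c(\Sigma^\circ)$ is non-negative and $t,n<\infty$. Let $F$ be a continuous, non-negative, non-decreasing function of finitely many variables $(\Phi,\rho_i)$, with $\rho_i\ge0$ smooth. Then $\langle\Theta F\rangle\ge\langle\Theta\rangle\langle F\rangle$.
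\end{proposition}

\begin{proof}
By monotone convergence we may assume that $F$ is bounded.

\emph{Step 1: regularization.} Let $Q=|\Sigma|c^2+\int\wick{X^2}\,dv$. It is enough to prove the inequality for the normalizations of the finite measures
\begin{equation}\label{approx}
e^{-M_a(\tilde f)-\eps Q}\,\nu,\qquad 0<a<2,\quad\eps>0,\quad0\le\tilde f\in C_c(\Sigma^\circ).
\end{equation}
Indeed, take $\tilde f=\mu f_0/(4-2a)$. Let $a\uparrow2$ and then $f_0\uparrow1$, using \eqref{defM} and bounded convergence. Then let $\eps\downarrow0$. In this last limit the densities are dominated by $e^{-\mu M(\Sigma)}(1+e^{-\int\wick{X^2}})$, which is integrable by \eqref{L2}.

\emph{Step 2: finite elements.} The conformal class of $g$ contains a flat metric with conical singularities, which is that of a polyhedral surface \cite{Tro}. Every polyhedral surface has a triangulation by acute Euclidean triangles \cite{BZ,Sar}. Subdivide it $j$ times through the midpoints of the edges. Let $E_j\subset H^1(\Sigma)$ be the space of continuous piecewise affine functions, with hat basis $(e_v)$. These spaces increase with $j$. Their union is dense, since smooth functions that are constant near the cone points are dense in $H^1$.

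Subdivision does not change the angles. For distinct vertices $v,v'$, the cotangent formula therefore gives
\begin{equation}\label{stiff}
-\frac1{2\pi}\int\nabla e_v\cdot\nabla e_{v'}\ge c_*>0\qquad\text{if $v$ and $v'$ are adjacent},
\end{equation}
with $c_*$ independent of $j$. Otherwise the integral vanishes.

Let $X_j$ be the mean zero projection of $X$ onto $E_j$ for the Dirichlet form, and put $\phi=c+X_j\in E_j$. We replace $M_a$, $M_\al$, $Q$ and $(\Phi,\rho_i)$ by their conditional expectations given $(c,X_j)$. By martingale convergence, these converge to the original objects as $j\to\infty$.

The conditional expectation of $M_\al$ is $e^{\al\phi}$ times a deterministic positive measure. So the resulting functions $\Theta_j$ and $F_j$ are non-decreasing in the vertex values $\phi_v$, by Lemma \ref{LEM:gas}(ii). Also $Q_j=\int\phi^2dv$ up to a constant, and $e^{-\eps Q_j}\to e^{-\eps Q}$ in $L^1(\nu)$ by Jensen's inequality.

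The conditional expectation of $M_a(\tilde f)$ is a sum over the triangles $\triangle$ of terms
\[
m_\triangle=\int_\triangle e^{a\phi}\,w_j\,dv,
\]
with deterministic weights $w_j\ge0$. We replace this sum by $\sum_\triangle\tau(m_\triangle)$, where
\[
\tau(x)=\delta(1-e^{-x/\delta}),\qquad\delta=c_*/16.
\]
Since $M_a$ has no atoms, $\max_\triangle m_\triangle\to0$. Hence the new sum still converges to $M_a(\tilde f)$. It is thus enough to prove the inequality for $\Theta_j$ and $F_j$, for large $j$, under the measure on $E_j$ with log-density
\[
-\frac1{4\pi}\int|\nabla\phi|^2+\frac s{|\Sigma|}\int\phi\,dv-\eps\int\phi^2dv-\sum_\triangle\tau(m_\triangle).
\]

\emph{Step 3: the lattice condition.} Let $v\ne v'$. As $\tau$ is concave and $0\le e_v\le1$,
\[
\partial_v\partial_{v'}\tau(m_\triangle)\le\tau'(m_\triangle)\,\partial_v\partial_{v'}m_\triangle\le4m_\triangle\tau'(m_\triangle)\le4\delta.
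\]
The mixed derivative of the log-density vanishes unless $v$ and $v'$ are adjacent. In that case they share two triangles, and by \eqref{stiff} the mixed derivative is at least
\[
c_*-2\eps\int e_ve_{v'}\,dv-8\delta.
\]
This is positive for large $j$. A probability density on $\R^d$ whose logarithm has non-negative mixed derivatives satisfies the FKG inequality (see \cite{GRS}). This completes the proof.
\end{proof}

\begin{corollary}\label{COR:FKG}
Let $\mu,\ld>0$.

\textup{(i)} For all test densities and all $b$, we have $\langle\Xi(\ld M_\al)\one_{\Omega_b}\rangle\ge\langle\Xi(\ld M_\al)\rangle\langle\one_{\Omega_b}\rangle$.

\textup{(ii)} The quantity $\langle\Xi(\ld M_\al)\rangle\in[1,\infty]$ is non-decreasing in each weight $a_j<2$.
\end{corollary}

\begin{proof}
By \eqref{Coulomb} and Lemma \ref{LEM:gas}, $\Xi(\ld M_\al)$ is an increasing limit of functions $\Theta$ as in Proposition \ref{PROP:FKG}. Likewise $\one_{\Omega_b}$ is an increasing limit of functions $F$. This gives (i).

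For (ii), let $a_j\le a_j'<2$, and use primes for the objects associated with $(a_j')$. Take
\[
F=\exp\sum_j(a_j'-a_j)(\Phi,\rho_{j,\delta}),
\]
where $\rho_{j,\delta}$ is a standard mollifier at $z_j$. By Girsanov's theorem, weighting $\nu$ by $F$ replaces $s$ by $s'$ and $H$ by $H_\delta=H+\sum_j(a_j'-a_j)G\rho_{j,\delta}$, up to a constant factor. We have $H-C\le H_\delta\le H'+C$, and $H_\delta\to H'$ locally uniformly in $\Sigma^\circ$. By dominated convergence and the negative moments of $M_0$,
\[
\langle\Theta\rangle\le\frac{\langle\Theta F\rangle}{\langle F\rangle}\longrightarrow\langle\Theta\rangle'\qquad\text{as }\delta\to0.
\]
It remains to let $\Theta$ increase to $\Xi(\ld M_\al)$.
\end{proof}

\appendix
\section{Gaussian toolbox}\label{SEC:app}

\begin{lemma}\label{LEM:shift}
Let $X,Y$ be as in Subsection \ref{SUB:scale}, and let $q>1$ and $L\ge0$. There is $C$ such that, for all measurable $\Psi\ge0$ and all $f,f'\in C_c^\infty(D)$,
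\[
\E\big[\Psi(X+f,Y+f')\,e^{-2L\|X\|^2}\big]\le e^{C(\|f\|_\nabla^2+\|f'\|_\nabla^2)}\,\E\big[\Psi(X,Y)^q\,e^{-qL\|X\|^2}\big]^{1/q}.
\]
\end{lemma}

\begin{proof}
We have $2\|X\|^2\ge\|X+f\|^2-2\|f\|^2$ and $\|f\|\lesssim\|f\|_\nabla$. Apply the Cameron--Martin formula and H\"older's inequality to $\Psi e^{-L\|\cdot\|^2}$. The density of the shift has $L^{q'}$ norm $\exp\big(\frac{q'-1}2(\|f\|_\nabla^2+\|f'\|_\nabla^2)\big)$.
\end{proof}

\begin{lemma}\label{LEM:quad}
Let $X$ be a centered Gaussian field with Cameron--Martin space $\mathcal H$. Let $AX,B_1X,B_2X,\dots$ be measurable linear functions of $X$ with values in separable Hilbert spaces. Assume that the kernels of the $B_i$ in $\mathcal H$ have trivial intersection. Then, for some $N$,
\[
\E\exp\Big(\|AX\|^2-N\sum_{i\le N}\|B_iX\|^2\Big)<\infty.
\]
\end{lemma}

\begin{proof}
The operators $A$ and $B_i$ are Hilbert--Schmidt on $\mathcal H$. We claim that for some $N$ the trace class operator $S_N=A^*A-N\sum_{i\le N}B_i^*B_i$ satisfies $S_N\le\frac14$. Otherwise there are unit vectors $f_N$ with
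\[
\|Af_N\|^2>\tfrac14+N\sum_{i\le N}\|B_if_N\|^2.
\]
Then $B_if_N\to0$ for each $i$, so $f_N\to0$ weakly. As $A$ is compact, $Af_N\to0$, which is a contradiction. For such $N$, the expectation equals $\det(1-2S_N)^{-1/2}<\infty$.
\end{proof}

\begin{lemma}\label{LEM:ball}
Let $\xi$ be a smooth, stationary, centered Gaussian field on $\R^2$. There is $C$ such that, for all $\ell\ge1$ and $\eps\in(0,1)$,
\[
\Prob\Big(\sup_{|x|\le\ell}|\xi(x)|\le\eps\Big)\ge\exp(-C\ell^2\eps^{-3}).
\]
\end{lemma}

\begin{proof}
Choose $b$ such that $|\nabla\xi|\le b$ on a unit square with probability at least $\frac12$. Cover the disc by $O(\ell^2)$ unit squares. The event occurs if this gradient bound holds on each square, and if $|\xi|\le\eps/2$ at the $O(\ell^2\eps^{-2})$ points of a fine enough grid. Each of the latter conditions has probability $\gtrsim\eps$. All these events are convex and symmetric. By the Gaussian correlation inequality \cite{Roy}, the probability of their intersection is at least the product of their probabilities.
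\end{proof}

\end{document}
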